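\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\el}{\langle}
\newcommand{\er}{\rangle}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\oo}{\infty}
\newcommand{\eps}{\varepsilon}
\newcommand{\crit}{\mathrm{c}}
\newcommand{\pin}{\mathrm{pin}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\allowdisplaybreaks

\title[Vanishing critical magnetization]
{Vanishing critical magnetization\\ in the quantum XY model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the spontaneous magnetization of the spin-$\frac12$ XY
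model in dimension $d\geq3$ is a continuous function of the
temperature, and hence vanishes at the critical point. Equivalently,
the condensate density of the half-filled hard-core Bose gas does not
jump. For two coupled layers the result also covers the quantum
critical point of the ground state, in dimension $d\geq2$. The proof
uses a space--time representation, the Lee--Yang theorem and an
infrared bound.
\end{abstract}

\maketitle

\section{Introduction}\label{intro_sec}

The spin-$\frac12$ XY model is the simplest quantum spin system with a
continuous symmetry. It is equivalent to a gas of hard-core lattice
bosons at half filling~\cite{mm}. Dyson, Lieb and Simon~\cite{dls}
proved that in dimension $d\geq3$ it orders at low temperature, which
for the bosons means Bose--Einstein condensation. We show here that
the order sets in continuously.

For the classical Ising model the corresponding fact follows from the
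exact solution when $d=2$. It is due to Aizenman and
Fern\'andez~\cite{af} when $d\geq4$, and to Aizenman, Duminil-Copin
and Sidoravicius~\cite{adcs} when $d=3$. Bj\"ornberg~\cite{bjo}
extended the last argument to the transverse-field Ising model, both
at positive temperature and in the ground state. To our knowledge, no
such result has been available for an interacting short-range quantum
model with a continuous symmetry.

We use the Pauli matrices
\[
X=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
Z=\begin{pmatrix}1&0\\0&-1\end{pmatrix}
\]
as the two interacting components, so that all matrices are real. For
a set $A$ of sites write $X_A=\prod_{x\in A}X_x$ and
$Z_A=\prod_{x\in A}Z_x$, and put
\[
h_{xy}=X_xX_y+Z_xZ_y.
\]
The XY model itself has no parameter which can destroy the order of
the ground state. To include a quantum critical point we therefore
take two copies of the lattice, coupled site by site. Let
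$\TT_n=(\ZZ/2n\ZZ)^d$ and $V_n=\TT_n\times\{1,2\}$, and identify
$\TT_n$ with the first layer. The Hamiltonian is
\[
H_n=-\sum_{e}J_eh_e-\gamma\sum_{x\in V_n}Z_x .
\]
Here $J_e=\lambda>0$ if $e$ joins nearest neighbours within a layer,
$J_e=\delta\geq0$ if $e$ is a \emph{rung} joining the two copies of a
site, and $\gamma\geq0$. \emph{The case $\delta=0$ is the usual XY
model.} For
\[
\theta=(\beta,\lambda,\delta)\in\Theta:=(0,\oo]\times(0,\oo)\times[0,\oo)
\]
let $\el A\er_{n,\theta,\gamma}=\tr(Ae^{-\beta H_n})/\tr(e^{-\beta H_n})$.
The ground state $\beta=\oo$ is understood as the limit $\beta\to\oo$
at fixed $n$.

The \emph{spontaneous magnetization} and the \emph{long-range order
parameter} are
\[
M(\theta)=\lim_{\gamma\downarrow0}\liminf_{n\to\oo}\,
\el Z_0\er_{n,\theta,\gamma},\qquad
\rho_n(\theta)=\frac1{|\TT_n|}\sum_{x\in\TT_n}\el h_{0x}\er_{n,\theta,0}.
\]
In the bosonic picture, $\rho_n/4$ is the density of particles with
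zero momentum. The \emph{critical point} is
\[
\lambda_\crit=\lambda_\crit(\beta,\delta)=\inf\{\lambda>0:M(\beta,\lambda,\delta)>0\}.
\]
Let $\Theta_d=\Theta$ for $d\geq3$, and let $\Theta_2$ be the part of
$\Theta$ where $\beta=\oo$. (For $d=2$ and $\beta<\oo$ there is no
order, by the Mermin--Wagner theorem.) Our main result is as follows.

\begin{theorem}\label{main_thm}
Let $d\geq2$. The function $M$ is continuous on $\Theta_d$, and
$\rho_n(\theta)\to M(\theta)^2$ for each $\theta\in\Theta_d$. In
particular, if $\beta<\oo$ and $d\geq3$, or $\beta=\oo$ and $d\geq2$,
then
\[
M(\beta,\lambda_\crit,\delta)=0
\]
whenever $0<\lambda_\crit<\oo$.
\end{theorem}

We have $0<\lambda_\crit<\oo$ in the two cases of main interest, see
Remark~\ref{crit_rk}. The first is the thermal transition of the XY
model ($\delta=0$, $\beta<\oo$, $d\geq3$). Here $M$ depends only on
$\beta\lambda$, so the theorem gives continuity in the temperature.
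The second is the superfluid--insulator transition in the ground state
of the bilayer ($\delta>0$, $\beta=\oo$, $d\geq2$).

The inequality $\limsup\rho_n\leq M^2$ is an instance of results of
Griffiths~\cite{griffiths} and of Koma and Tasaki~\cite{kt}. The
converse inequality is not known for general systems; see~\cite{lsy}
for a discussion in the context of Bose gases.

Theorem~\ref{main_thm} is deduced from the next result, which holds in
every dimension. Let $\GG$ be the graph on $\ZZ^d\times\{1,2\}$ formed
by the edges with $J_e>0$.

\begin{theorem}\label{limit_thm}
Let $d\geq1$ and $\theta\in\Theta$, and let $e_1,\dots,e_k$ be edges
in one connected component of $\GG$. If $n_j\to\oo$,
$\theta_j\to\theta$ and $0\leq\gamma_j\to0$, then
\[
\el h_{e_1}\cdots h_{e_k}\er_{n_j,\theta_j,\gamma_j}
\]
converges, and the limit does not depend on the choice of sequences.
\end{theorem}

Taking $k=1$ shows that the energy per site is continuous in $\beta$,
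so there is no latent heat at any temperature. For the Ising model
this was proved by Bodineau~\cite{bodineau} and, in greater
generality, by Raoufi~\cite{raoufi}. For classical rotators,
\cite{mmp,fp} describe the translation-invariant states at those
temperatures where the energy is assumed continuous. Reflection
positivity and continuous symmetry alone do not exclude a
jump~\cite{ves}.

As in~\cite{adcs,bjo}, we first show that different ways of taking the
infinite-volume limit give the same invariant correlations, and then
apply an infrared bound. In those works the first step rests on the
switching lemma and on percolation of random currents. We argue
differently, in three stages.

First we write the model as an average of locally modified
ferromagnets, by a Poisson expansion of the kind used
in~\cite{toth,an,ueltschi}. We show that a modification accompanied by
a strong enough local field can only increase the magnetization
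elsewhere (Proposition~\ref{local_prop}). Trading couplings against a
field in this way goes back to~\cite{abf}. The difficulty here is that
a modification contains off-diagonal operators inserted at fixed
times, and Lemma~\ref{key_lem} is needed to control these.

Next we place modifications on a sparse set and remove the local field
by analytic continuation (Proposition~\ref{sparse_prop}). This uses
the Lee--Yang theorem of Asano~\cite{asano} and of Suzuki and
Fisher~\cite{sf}, together with Vitali's theorem as in~\cite{lp,fr}.

Finally we deduce that no limit of torus states gives a modification
more weight than the plus boundary condition does
(Lemma~\ref{jensen_lem}). Since the weights average to one in every
state, they must be equal.

The argument needs the correlation inequalities of
Section~\ref{ineq_sec}. For that reason it does not cover higher spin
or the Heisenberg antiferromagnet.

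Throughout, $c$ and $C$ denote positive constants whose values may
change from line to line. They may depend on $d$ and $\theta$, and on
the set $B$ and integer $k$ fixed in Section~\ref{local_sec}.

\section{Graphical representation}\label{graphical_sec}

We begin with a class of time-dependent systems which contains the XY
model and all the modifications of it that we shall need. We then
prove correlation inequalities for this class, and apply them to local
modifications.

\subsection{Space--time spin representation}\label{spin_sec}

A \emph{string} is an operator $X_A$ or $Z_A$. A \emph{ferromagnet}
consists of
\begin{itemize}
\item[(a)] a finite set of sites, and a circle of times of length $r\geq1$;
\item[(b)] an operator $K(t)$ which is a linear combination of
strings, with nonnegative and piecewise constant coefficients;
\item[(c)] finitely many \emph{gates}, each attached to a time. A gate
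is an operator $1+aX_e+bZ_e$, where $e$ is a pair of sites and
$0\leq a,b\leq\frac12$.
\end{itemize}
The coefficient of $Z_x$ in $K(t)$ is called the \emph{field} at
$(x,t)$. The partition function $\Xi$ is the trace of the time-ordered
exponential of $\int_0^rK(t)\,dt$, with the gates inserted at their
times. Earlier times stand to the left, and operators with equal times
are given a fixed order. The XY model is the case $K=-H_n$, $r=\beta$,
with no gates.

A \emph{$Z$-monomial} is a finite product
$O=Z_{x_1}(t_1)\cdots Z_{x_m}(t_m)$, and $X$-monomials are defined in
the same way. The expectation $\el O\er$ is the trace with these
further insertions, divided by $\Xi$. An insertion at the time of a
gate is placed just after the gate.

Expand the trace in the eigenbasis of $Z$. This writes $\Xi$ as the
mass of a positive measure on trajectories $s_x(t)\in\{-1,+1\}$. Each
string $X_A$ in $K$ flips the spins of $A$ at the points of a Poisson
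process, and the $Z$-strings contribute the exponential of their time
integral. A gate either flips its two spins, with weight $a$, or
leaves them unchanged, with weight $1+bs_xs_y$. In this representation
a $Z$-monomial is a product of spins, while an $X$-monomial is a
product of nonnegative matrices. The same holds with $X$ and $Z$
exchanged. Hence every monomial satisfies
\begin{equation}\label{g1_eq}
0\leq\el O\er\leq1 .
\end{equation}
It follows that
\begin{equation}\label{lip_eq}
\parbox{0.85\textwidth}{raising coefficients by a total amount
$\kappa$, summed over strings and integrated over time, raises
$\log\Xi$ by an amount in $[0,\kappa]$; and inserting a gate
multiplies $\Xi$ by a factor in $[1,2]$.}
\end{equation}

Let $S$ be a string, and let $t<t'$ be times between which no gate
acts on the sites of $S$. Let $U$ be the integral over $(t,t')$ of
those terms of $K$ which anticommute with $S$. Write $\|U\|$ for the
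integral of their coefficients. Conjugation by $S$ reverses the sign
of exactly these terms, so
\begin{equation}\label{dis_eq}
\el S(t)S(t')\er=\el e^{-2U}\er\geq e^{-2\|U\|}.
\end{equation}
Here $e^{-2U}$ is a power series in monomials of the type opposite to
$S$, and the inequality follows from the representation in which these
are diagonal. The identity in~\eqref{dis_eq} remains valid in the
presence of another insertion, provided that this commutes with $S$ or
lies outside $[t,t']$.

\begin{lemma}\label{lower_lem}
Let $S$ be a string and $I=(t_0,t_0+\frac12)$. Suppose that during $I$
no gate acts on the sites of $S$, the coefficient of $S$ is at least
$\kappa$, and the coefficients of the strings anticommuting with $S$
have sum at most $\kappa'$. Then
$\el S(t)\er\geq\frac\kappa2e^{-\kappa/2-\kappa'}$ for
$t\in[t_0,t_0+\frac12)$.
\end{lemma}

\begin{proof}
Let $\el\cdot\er'$ refer to the ferromagnet in which the coefficient
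of $S$ is lowered by $\kappa$ on $I$. Expanding the exponential and
using~\eqref{g1_eq},
\[
\el S(t)\er=\frac{\el S(t)\exp(\kappa\int_IS)\er'}{\el\exp(\kappa\int_IS)\er'}
\geq \kappa e^{-\kappa/2}\int_I\el S(t)S(t')\er'\,dt'.
\]
Now apply~\eqref{dis_eq}.
\end{proof}

To \emph{pin} a finite union of time intervals is to restrict the
$Z$-trajectories to equal $+1$ there. By dominated convergence, this
is the limit of adding a field which tends to $+\oo$ on these
intervals, up to a constant factor in $\Xi$. Our estimates never
depend on the field in the region to be pinned, so they hold for
pinned ferromagnets also.

\subsection{Correlation inequalities}\label{ineq_sec}

Fix a space--time point $(v,u)$, and define the \emph{response}
\[
R(O)=\el Z_v(u)\,O\er-\el Z_v(u)\er\el O\er .
\]
If $S$ is a string, then $R(S(t))$ is the derivative of
$\el Z_v(u)\er$ with respect to the coefficient of $S$ at time $t$.
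Also, $R(O)$ is the derivative of $\el O\er$ with respect to the field
at $(v,u)$.

The sign inequalities in the next lemma are those of
Gallavotti~\cite{gallavotti} and Suzuki~\cite{suzuki}, see
also~\cite{blu}. The inequality~\eqref{leb_eq} is a version of one of
Lebowitz~\cite{lebowitz}. We give the proof, by Ginibre's
method~\cite{ginibre}, because we need to allow gates.

\begin{lemma}\label{corr_lem}
We have $R(O)\geq0$ for every $Z$-monomial and $R(O)\leq0$ for every
$X$-monomial. If $O$ and $P$ are monomials of the same type, then
\begin{equation}\label{leb_eq}
|R(OP)|\,\el P\er\leq|R(O)|+|R(P)|.
\end{equation}
\end{lemma}

\begin{proof}
Take two copies of the system, indicated by superscripts $1$ and $2$.
At each site let $\Omega=2^{-1/2}(|{+}{+}\er+|{-}{-}\er)$, and use the
orthonormal basis $\Omega$, $Z^1\Omega$, $X^2\Omega$, $Z^1X^2\Omega$.
In the product basis, $Z^1_A$ and $X^2_A$ are permutation matrices.
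The matrices $q_A=Z_A^1Z_A^2$ and $p_A=X^1_AX^2_A$ are diagonal, with
entries $\pm1$. Therefore
\[
Z_A^1\pm Z_A^2=Z^1_A(1\pm q_A)\quad\mbox{and}\quad
X^2_A\pm X^1_A=X^2_A(1\pm p_A)
\]
have nonnegative entries, and so does $K^1+K^2$. For a gate
$g=1+aX_e+bZ_e$ we use that $X_e$ and $Z_e$ commute, and find
\begin{multline*}
g^1g^2=(1+a^2p_e+b^2q_e)+aX^2_e(1+p_e)+bZ^1_e(1+q_e)\\
+ab\,Z^1_eX^2_e(1+p_eq_e).
\end{multline*}
This has nonnegative entries too.

Let $O,P$ be $Z$-monomials. Then $O^1-O^2=O^1(1-q_O)$ and
$P^1P^2=q_P$, where $q_O$ and $q_P$ are products of diagonal
insertions with entries $\pm1$. Expand the doubled trace in the
product basis, with the insertion
\[
\big(Z^1_v(u)-Z^2_v(u)\big)\big(O^1-O^2\big)\big(1\pm P^1P^2\big).
\]
Every term is nonnegative. Dividing by $2\Xi^2$ gives
\[
R(O)\pm\big(R(OP)\el P\er-\el OP\er R(P)\big)\geq0 .
\]
For $X$-monomials we use $O^2-O^1=O^2(1-p_O)$ in place of $O^1-O^2$,
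and obtain the same inequality with $-R(O)$ in place of $R(O)$. The
lemma follows, using~\eqref{g1_eq}.
\end{proof}

Thus $\el Z_v(u)\er$ increases with the coefficients of $Z$-strings
and decreases with those of $X$-strings. Moreover, the expectation of
any $Z$-monomial increases with the fields, and hence under pinning.

\begin{lemma}\label{exp_lem}
Let $U$ be a time integral of strings of one type, with nonnegative
coefficients of total mass $\|U\|$. Suppose that each string occurring
in $U$ has expectation at least $c\in(0,1]$ at the times where it
occurs. Then
\[
|R(e^{-2U})+2R(U)|\leq2\big(e^{2\|U\|/c}-1\big)|R(U)| .
\]
\end{lemma}

\begin{proof}
Let $O_1,\dots,O_m$ be insertions occurring in $U$. Induction
with~\eqref{leb_eq} gives
$|R(O_1\cdots O_m)|\leq c^{1-m}\sum_i|R(O_i)|$. The numbers $R(O_i)$
all have the same sign, so integration gives
$|R(U^m)|\leq m(\|U\|/c)^{m-1}|R(U)|$. Multiply by $2^m/m!$ and sum
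over $m\geq2$.
\end{proof}

\subsection{Local modifications}\label{local_sec}

From now on $\theta$ is fixed. If $\beta<\oo$ we absorb $\beta$ into
the couplings, so that $\beta=r=1$. If $\beta=\oo$ then $r$ is finite
and will eventually tend to infinity.

Our first task is to bound the response to an off-diagonal insertion
by the response to a nearby field.

\begin{lemma}\label{key_lem}
Let $e=xy$ be an edge of $\GG$, let $N$ consist of $x$, $y$ and their
neighbours, and let $I=(t_0,t_0+\frac12)$. Suppose that during $I$ no
gate acts on $N$, and that the only strings of $K$ involving sites of
$N$ are the following:
\begin{itemize}
\item $X_f$ with coefficient $J_f$, for each edge $f$ of $\GG$ meeting $N$;
\item $Z_f$ with coefficient at most $J_f$, for the same edges;
\item $Z_w$ with coefficient in $[1,2]$, for each $w\in N$.
\end{itemize}
If $(v,u)\notin N\times\overline I$, then
\[
|R(X_e(t_0))|\leq C\mathcal L,\qquad\mbox{where }
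\mathcal L=\sum_{w\in N}\int_IR(Z_w(t))\,dt .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lower_lem}, for $t\in I$ we have $\el Z_w(t)\er\geq c$
for $w\in N$, and $\el X_f(t)\er\geq c$ for each edge $f$ containing
$x$. For $w,w'\in N$ and $t,t'\in I$, Lemma~\ref{corr_lem} then gives
\begin{equation}\label{zz_eq}
\begin{gathered}
\el Z_w(t)Z_{w'}(t')\er\geq c^2,\\
R(Z_w(t)Z_{w'}(t'))\leq C\big(R(Z_w(t))+R(Z_{w'}(t'))\big).
\end{gathered}
\end{equation}
Write $T(t)=|R(X_e(t))|$.

We first move the insertion in time. For $t\in I$ let
$P=X_e(t_0)X_e(t)$, and let $U$ be the integral associated with $P$
in~\eqref{dis_eq}. It consists of one- and two-site $Z$-strings on
$N$, and $\|U\|\leq C$. Hence $\el P\er\geq c$. By
Lemma~\ref{exp_lem} and~\eqref{zz_eq},
\[
|R(P)|=|R(e^{-2U})|\leq CR(U)\leq C\mathcal L .
\]
Applying~\eqref{leb_eq} with $O=X_e(t)$ gives
\begin{equation}\label{move_eq}
T(t_0)\leq C\big(T(t)+\mathcal L\big),\qquad t\in I .
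\end{equation}

Next we bound a time integral of $T$. For $t<t'$ in $I$, the integral
associated with $Z_x(t)Z_x(t')$ in~\eqref{dis_eq} is
\[
U'=\sum_{f\ni x}J_f\int_t^{t'}X_f(s)\,ds,
\]
and $R(U')\leq0$. By Lemma~\ref{exp_lem} there is a constant
$\tau\in(0,\frac12)$ such that $R(e^{-2U'})\geq|R(U')|$ whenever
$t'-t\leq\tau$. For such times, by~\eqref{zz_eq},
\[
J_e\int_t^{t'}T(s)\,ds\leq R(Z_x(t)Z_x(t'))
\leq C\big(R(Z_x(t))+R(Z_x(t'))\big).
\]
Let $I_1,I_2,I_3$ be the consecutive thirds of $(t_0,t_0+\tau)$.
Integrating over $t\in I_1$ and $t'\in I_3$ shows that
$\int_{I_2}T\leq C\mathcal L$. To finish, integrate~\eqref{move_eq}
over $I_2$.
\end{proof}

Now fix an integer $k\geq1$ and a finite connected set $B$ of sites of
$\GG$, with edge set $E_B$. Let $B^+$ consist of $B$ and its
neighbours, and let $Q=B^+\times[0,1]$. A \emph{pattern} is a list
\[
\xi=\big((e_1,t_1),\dots,(e_l,t_l)\big),\qquad
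0\leq l\leq k,\quad e_i\in E_B,\quad 0<t_1<\dots<t_l<\tfrac12 .
\]
Put $t_\xi=t_k$ if $l=k$, and $t_\xi=\frac12$ otherwise. Given a small
number $a>0$ and $\eta\in\CC$, the \emph{$(\xi,\eta)$-modification}
consists of three changes:
\begin{itemize}
\item subtract $a\sum_{e\in E_B}h_e$ from $K(t)$ for $t\in[0,t_\xi]$;
\item insert the gate $g_{e_i}=1+ah_{e_i}$ at time $t_i$, for each $i$;
\item add the field $\eta$ on $Q$.
\end{itemize}
We always take $a\leq\frac13$ and
$a\leq\frac12\min_{e\in E_B}J_e$.

Let $\EE_\xi$ denote expectation over the random pattern formed by a
rate-one Poisson process on $E_B\times(0,\frac12)$, of which at most
the first $k$ points are kept. Write $\Xi[\xi]$ for the partition
function after the $(\xi,0)$-modification. Then
\begin{equation}\label{avg_eq}
\EE_\xi\,\Xi[\xi]=\Xi .
\end{equation}
To see this, write $K=K'+\sum_{e\in E_B}(g_e-1)$ on $[0,\frac12]$,
where $K'=K-a\sum_{e\in E_B}h_e$. Let $\mathcal U$ and $\mathcal U'$
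be the evolutions generated by $K$ and $K'$. Duhamel's formula reads
\[
\mathcal U(s,t)=e^{-|E_B|(t-s)}\mathcal U'(s,t)
+\sum_{e\in E_B}\int_s^te^{-|E_B|(s'-s)}\,
\mathcal U'(s,s')\,g_e\,\mathcal U(s',t)\,ds' ,
\]
and iterating it $k$ times gives~\eqref{avg_eq}.

We call a ferromagnet \emph{plain in $Q$} if it has no gates or
pinning in $Q$, and if for $t\in[0,1]$ the terms of $K(t)$ involving
sites of $B^+$ are exactly the $J_fh_f$, for the edges $f$ of $\GG$
which meet $B^+$.

\begin{proposition}\label{local_prop}
There is $a_0>0$ such that the following holds for all $a\leq a_0$,
all patterns $\xi$ and all $\eta\geq2$. If a ferromagnet is plain in
$Q$, and $(v,u)\notin Q$, then the $(\xi,\eta)$-modification does not
decrease $\el Z_v(u)\er$.
\end{proposition}

\begin{proof}
We reach the modified system along a path on which $\el Z_v(u)\er$
never decreases. Raising the field on $Q$ at unit speed increases this
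quantity at the rate
\[
\mathcal L_Q=\sum_{w\in B^+}\int_0^1R(Z_w(t))\,dt\geq0 .
\]
We begin by raising the field on $Q$ to $1$.

Next we lower the coefficients of $Z_e$, $e\in E_B$, by $a$ on
$[0,t_\xi]$. When this is done at unit speed, Lemma~\ref{lower_lem}
and~\eqref{leb_eq} bound the rate of loss by $C\mathcal L_Q$. So there
is no loss if we raise the field by $Ca$ at the same time.

Then, for $i=1,\dots,l$ in this order, we insert
$e^{\alpha X_{e_i}}$ at time $t_i$ and raise $\alpha$ from $0$ until
$\tanh\alpha=a':=a/(1-a)$. Up to a constant factor this is the gate
$1+(\tanh\alpha)X_{e_i}$. The later gates are not yet present, so
Lemma~\ref{key_lem} applies with $t_0=t_i$, as long as the field is at
most $2$. The rate of loss is $|R(X_{e_i}(t_i))|\leq C\mathcal L_Q$,
and we compensate it by raising the field at speed $C$. So far the
field has reached at most $1+Ca$. We choose $a_0$ so that this is at
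most $2$.

The remaining changes need no compensation. We lower the coefficients
of $X_e$, $e\in E_B$, by $a$ on $[0,t_\xi]$, and raise the field to
$\eta$. Finally we replace the gates one at a time, using
\[
1+ah_e=(1-a)(1+a'X_e)+a(1+Z_e).
\]
This shows that the value of $\el Z_v(u)\er$ with the gate $1+ah_e$ is
a weighted average of its values with the insertions $1+a'X_e$ and
$1+Z_e$. Apply Lemma~\ref{corr_lem} to the system without this gate.
It shows that the first insertion lowers $\el Z_v(u)\er$ and the
second raises it. So the replacement causes no loss.
\end{proof}

We assume from now on that $a\leq a_0$. Consider the ratio of the
modified to the unmodified partition function. Its logarithmic
derivative with respect to the field at $(v,u)$ is the change in
$\el Z_v(u)\er$ caused by the modification. Hence, under the
conditions of Proposition~\ref{local_prop},
\begin{equation}\label{ratio_eq}
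\mbox{this ratio is nondecreasing in the fields outside }Q .
\end{equation}

\section{The infinite-volume limit}\label{infvol_sec}

In this section we prove Theorem~\ref{limit_thm}. We first estimate
the effect of many well-separated modifications under the plus
boundary condition, and then transfer the estimate to the torus.

\subsection{Sparse modifications}\label{sparse_sec}

Space--time is the product of $\ZZ^d\times\{1,2\}$ with the unit
circle if $\beta=1$, and with $\RR$ if $\beta=\oo$. It carries
translations by $y\in\ZZ^{d'}$. Here $d'=d$ if $\beta=1$, while if
$\beta=\oo$ then $d'=d+1$ and the last coordinate is time.

A \emph{box} is a set $\Gamma=\Lambda\times\{1,2\}\times I$, where
$\Lambda\subset\ZZ^d$ is a finite rectangle and $I$ is the whole
circle, respectively a bounded interval. Let $\Gamma_L$ be the box
with $\Lambda=[-L,L]^d$ and, if $\beta=\oo$, with $I=[-L,L]$. We take
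$L$ so large that $Q\subset\Gamma_{L-1}$. A nonempty set $Y$ is
\emph{$L$-sparse in $\Gamma$} if $Y\subset4L\ZZ^{d'}$ and
$y+\Gamma_L\subset\Gamma$ for all $y\in Y$.

Let $\Xi_\Gamma$ be the partition function of the model with
parameters $\theta$ and $\gamma=0$, with everything outside $\Gamma$
pinned. To define it we place $\Gamma$ in a large torus. Only ratios
will matter, and these do not depend on the torus. Fix a pattern
$\xi$. Write $\Xi_\Gamma[Y,\eta]$ for the partition function after the
translate of the $(\xi,\eta)$-modification by each $y\in Y$ has been
applied. The following form of the Lee--Yang theorem is proved in the
Appendix.

\begin{lemma}\label{ly_lem}
If $\operatorname{Re}\eta>0$ then $\Xi_\Gamma[Y,\eta]\neq0$.
\end{lemma}

Consider the entire functions
\[
w_L(\eta)=\Xi_{\Gamma_L}[\{0\},\eta]\big/\Xi_{\Gamma_L}.
\]
By~\eqref{lip_eq} and the trajectory representation,
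$|w_L(\eta)|\leq Ce^{|B^+||\eta|}$, and $w_L(\eta)\geq c$ for
$\eta\geq0$. By~\eqref{ratio_eq}, $w_L(\eta)$ is nonincreasing in $L$
for each $\eta\geq2$. Vitali's theorem therefore shows that $w_L$
converges locally uniformly on $\CC$ to an entire function $w$. We put
$w_\xi=w(0)$. Bounded convergence in~\eqref{avg_eq} gives
\begin{equation}\label{avgw_eq}
\EE_\xi\,w_\xi=1 .
\end{equation}

\begin{proposition}\label{sparse_prop}
For each pattern $\xi$ and each $\eps>0$ there is $L$ such that
\[
\Xi_\Gamma[Y,0]\leq(e^\eps w_\xi)^{|Y|}\,\Xi_\Gamma
\]
for all boxes $\Gamma$ and all sets $Y$ which are $L$-sparse in
$\Gamma$.
\end{proposition}

\begin{proof}
We start with real $\eta\geq2$. Apply the modifications one at a time.
By~\eqref{ratio_eq}, the factor contributed by the modification at $y$
can only increase if we pin everything outside $y+\Gamma_L$. It then
equals $w_L(\eta)$. Hence
\begin{equation}\label{upper_eq}
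\Xi_\Gamma[Y,2]\leq w_L(2)^{|Y|}\,\Xi_\Gamma .
\end{equation}

Now let
\[
F(\eta)=\frac1{|Y|}\log\frac{\Xi_\Gamma[Y,\eta]}{\Xi_\Gamma[Y,0]} .
\]
For real $\eta\geq0$, the derivative $F'(\eta)$ is the average over
$y\in Y$ of the quantity $m_y(\eta)$, defined as the integral of
$\el Z_x(t)\er$ over $y+Q$ in the modified system. We claim that
\begin{equation}\label{sandwich_eq}
\frac{w'(\eta)}{w(\eta)}\leq m_y(\eta)\leq\frac{w_L'(\eta)}{w_L(\eta)}
\qquad\mbox{for }\eta\geq2 .
\end{equation}
The upper bound follows by pinning the complement of $y+\Gamma_L$. For
the lower bound, remove the modifications at the other points of $Y$
one at a time. By Proposition~\ref{local_prop} this does not increase
$m_y$. Then enlarge $\Gamma$ to $y+\Gamma_{L'}$, which does not
increase $m_y$ either, and let $L'\to\oo$.

By Lemma~\ref{ly_lem}, $F$ extends analytically to the half-plane
$\operatorname{Re}\eta>0$. The trajectory representation gives
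$\operatorname{Re}F(\eta)\leq|B^+|\operatorname{Re}\eta$ there, and
$0\leq F(2)\leq2|B^+|$. By the Borel--Carath\'eodory inequality, the
functions $F$ arising from all choices of $L$, $\Gamma$ and $Y$ form a
normal family.

Take any sequence of such choices with $L\to\oo$, and let $F_\oo$ be a
subsequential limit. By~\eqref{sandwich_eq} we have $wF_\oo'=w'$ on
$[2,\oo)$, and hence on the whole half-plane. Since
$0\leq F'\leq|B^+|$ on $[0,2]$, bounded convergence gives
\[
F(2)=\int_0^2F'(\eta)\,d\eta\longrightarrow\log\frac{w(2)}{w(0)} .
\]
The sequence was arbitrary, so this convergence as $L\to\oo$ is
uniform in $\Gamma$ and $Y$. Together with~\eqref{upper_eq} it yields
\[
\frac1{|Y|}\log\frac{\Xi_\Gamma[Y,0]}{\Xi_\Gamma}
\leq\log w_L(2)-F(2)=\log w(0)+o(1),
\]
as required.
\end{proof}

\subsection{Convergence on the torus}\label{torus_sec}

Consider the model on $V_n$, with a time circle of length $r$. The
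\emph{seam} consists of the sites with some spatial coordinate equal
to $n$, at all times. If $\beta=\oo$, it also contains all sites
during one time interval of length $1$. The complement of the seam is
a box. The total length $\Sigma$ of the seam is $o(n^dr)$ as $n\to\oo$
(and $r\to\oo$, if $\beta=\oo$).

\begin{lemma}\label{seam_lem}
Let $\Xi$ be the partition function on the torus, possibly with
modifications away from the seam, and let $\Xi^\pin$ be the same with
the seam pinned. Then $0\leq\log\Xi-\log\Xi^\pin\leq C\Sigma$,
uniformly for bounded $\lambda,\delta,\gamma$.
\end{lemma}

\begin{proof}
The first inequality holds because pinning discards trajectories. For
the second, delete all terms of $K$ which touch the seam.
By~\eqref{lip_eq} this costs at most $C\Sigma$. The spins are now
constant on each of the intervals making up the seam, and there are at
most $\Sigma$ such intervals. Expanding the product of the projections
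$\frac12(1+Z)$ and using~\eqref{g1_eq}, we see that all these spins
equal $+1$ with probability at least $2^{-\Sigma}$. Restoring the
deleted terms does not decrease the pinned partition function,
by~\eqref{lip_eq}.
\end{proof}

Let $n_j,\theta_j,\gamma_j$ be as in Theorem~\ref{limit_thm}. If
$\beta<\oo$ we rescale so that $\beta_j=1$. If $\beta=\oo$ we may
assume that each $\beta_j$ is finite, since a ground-state expectation
can be approximated at fixed $n_j$. Let $\Xi_j$ be the partition
function of the $j$th torus, and put
\[
W_j(\xi)=\Xi_j[\xi]/\Xi_j .
\]
This makes sense for large $j$, and by~\eqref{lip_eq} it is bounded
uniformly in $j$ and $\xi$.

\begin{lemma}\label{jensen_lem}
For each pattern $\xi$ we have $\limsup_jW_j(\xi)\leq w_\xi$.
\end{lemma}

\begin{proof}
Fix $\eps>0$ and take $L$ from Proposition~\ref{sparse_prop}. Let
$Y_j$ be the largest $L$-sparse set in the complement of the seam. Its
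size is of order $n_j^d\beta_j$. For $Y\subset Y_j$, let $\Xi_j[Y]$ be
the partition function with the $(\xi,0)$-modification applied at the
points of $Y$. We change the parameters to $\theta$ and $\gamma=0$,
and pin the seam. By~\eqref{lip_eq} and Lemma~\ref{seam_lem}, this
changes $\log\Xi_j$ and $\log\Xi_j[Y]$ by $o(|Y_j|)$, uniformly in
$Y$. Hence
\begin{equation}\label{torus_eq}
\Xi_j[Y]/\Xi_j\leq e^{o(|Y_j|)}(e^\eps w_\xi)^{|Y|},\qquad Y\subset Y_j .
\end{equation}

We next write the left side as a moment of bounded random variables.
Consider the $Z$-trajectories of the $j$th torus. Condition on
everything except the flips on the sets $y+(E_B\times(0,1))$ and the
spins on the sets $y+(B\times(0,1))$, for $y\in Y_j$. The remaining
weight factorizes over $y$. Let $\zeta_y$ be the total mass of the
factor at $y$, and let $\zeta^\xi_y$ be the same after the
modification.

The conditioning imposes one constraint at each site of the translate
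of $B$, namely the parity of the number of remaining flips there.
Apart from these constraints, the weights are bounded above and below
relative to the Poisson law of the flips. Thus
$\zeta_y,\zeta_y^\xi\leq C$. All flips occur in pairs, so both masses
vanish if the prescribed parities have odd sum. If the sum is even
then $\zeta_y\geq c$, because $B$ is connected and so the parities can
be realized with at most one flip per edge.

The variables $\omega_y=\zeta^\xi_y/\zeta_y$ therefore lie in $[0,C]$.
They are identically distributed, by translation invariance. Writing
$\EE$ for expectation over the unmodified trajectories, we have
\[
\Xi_j[Y]/\Xi_j=\EE\prod_{y\in Y}\omega_y,\qquad \EE\,\omega_y=W_j(\xi).
\]

Let $s>0$. Multiply~\eqref{torus_eq} by $s^{|Y|}$ and sum over
$Y\subset Y_j$. By Jensen's inequality, for any $y_0\in Y_j$,
\[
\exp\big(|Y_j|\,\EE\log(1+s\omega_{y_0})\big)
\leq\EE\prod_{y\in Y_j}(1+s\omega_y)
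\leq e^{o(|Y_j|)}(1+se^\eps w_\xi)^{|Y_j|}.
\]
Since $x-x^2/2\leq\log(1+x)\leq x$ for $x\geq0$, it follows that
$\limsup_jW_j(\xi)\leq e^\eps w_\xi+Cs$. Let $s$ and $\eps$ tend to
zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{limit_thm}]
Choose $B$ to contain the given edges $e_1,\dots,e_k$. By
Lemma~\ref{jensen_lem} and bounded convergence,
$\EE_\xi(W_j(\xi)-w_\xi)^+\to0$. By~\eqref{avg_eq}
and~\eqref{avgw_eq}, $\EE_\xi(W_j(\xi)-w_\xi)=0$. Therefore
\begin{equation}\label{L1_eq}
\EE_\xi|W_j(\xi)-w_\xi|\to0 .
\end{equation}

For $\tau\in(0,\frac12)$, let $\mathcal E_\tau$ be the event that the
random pattern has edges $e_1,\dots,e_k$ in this order, and that
$t_k<\tau$. This event has positive probability. Suppose that it
occurs, and delete from $K(t)$, $t\in[0,\tau]$, all terms involving
sites of $B$. The gates then commute with the evolution on $[0,\tau]$,
so they can be moved to time $0$. Afterwards we restore the original
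$K$. By~\eqref{lip_eq},
\[
\big|\log W_j(\xi)-\log\el g_{e_1}\cdots g_{e_k}\er_{n_j,\theta_j,\gamma_j}\big|
\leq C\tau\qquad\mbox{on }\mathcal E_\tau .
\]
By~\eqref{L1_eq}, every limit point of
$\el g_{e_1}\cdots g_{e_k}\er_{n_j,\theta_j,\gamma_j}$ thus lies
within a factor $e^{C\tau}$ of $\EE_\xi(w_\xi\mid\mathcal E_\tau)$.
The latter number does not depend on the sequences. Letting
$\tau\downarrow0$, we conclude that
\[
\el(1+ah_{e_1})\cdots(1+ah_{e_k})\er_{n_j,\theta_j,\gamma_j}
\]
converges to a limit which does not depend on the sequences. This
holds for every $a\in(0,a_0]$. The expression is a polynomial of
degree at most $k$ in $a$, so the same is true of the coefficient of
$a^k$.
\end{proof}

\section{Proof of the main result}\label{proof_sec}

For distinct sites $x,y,z$ one has
\[
h_{xy}h_{yz}+h_{yz}h_{xy}=2h_{xz},
\]
because $X_y$ and $Z_y$ anticommute. By induction along a path, each
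$h_{0x}$ with $x$ in the first layer is a polynomial in the operators
$h_e$ of that layer. Theorem~\ref{limit_thm} therefore provides
numbers $G_\theta(x)$ such that
\begin{equation}\label{G_eq}
\el h_{0x}\er_{n_j,\theta_j,\gamma_j}\to G_\theta(x)
\quad\mbox{whenever }n_j\to\oo,\ \theta_j\to\theta,\ 0\leq\gamma_j\to0 .
\end{equation}
In particular $G_\theta(x)$ is continuous on $\Theta$. Indeed, given
$\theta_j\to\theta$, we may take $\gamma_j=0$ and $n_j$ so large that
the left side of~\eqref{G_eq} is within $1/j$ of $G_{\theta_j}(x)$.

\subsection{The infrared bound}

For $p\in\frac\pi n\ZZ^d\cap(-\pi,\pi]^d$ let
\[
\hat G_n(p)=\sum_{x\in\TT_n}e^{ip\cdot x}\el h_{0x}\er_{n,\theta,0},
\qquad \hat L(p)=\sum_{i=1}^d(1-\cos p_i).
\]
The infrared bound of Dyson, Lieb and Simon states that, for $p\neq0$,
\begin{equation}\label{irb}
0\leq\hat G_n(p)\leq C_d\Bigg(\frac1{\beta\lambda\hat L(p)}
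+\sqrt{\frac{\lambda+\delta}{\lambda\hat L(p)}}\,\Bigg),
\end{equation}
where $C_d$ depends only on $d$.

We recall how~\eqref{irb} follows from~\cite[Sections~3 and~4]{dls}.
Regard the two spins on a rung as a single site. Then $H_n$ is a sum
of identical real on-site terms and of nearest-neighbour terms
$-\lambda S_xS_y$, where $S$ ranges over four real symmetric matrices.
Let $A=|\TT_n|^{-1/2}\sum_{x\in\TT_n}e^{ip\cdot x}Z_x$. For
Hamiltonians of this form, Gaussian domination bounds the Duhamel
two-point function of $A$ by $D=1/(2\beta\lambda\hat L(p))$. The
Falk--Bruch inequality then gives
$\el A^*A\er\leq D+\frac12\sqrt{DD'}$, where
$D'=\beta\el[A^*,[H_n,A]]\er\leq C_d\beta(\lambda+\delta)$. The same
applies to $X$. The case $\beta=\oo$ follows by taking the limit.

\begin{lemma}\label{rho_lem}
For $\theta\in\Theta_d$ the limit $\rho(\theta)=\lim_n\rho_n(\theta)$
exists, and $\rho$ is continuous on $\Theta_d$. Moreover
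$\rho(\theta)=\lim_{m\to\oo}\overline G_m(\theta)$, where
\[
\overline G_m(\theta)=\frac1{|\Lambda_m|^2}\sum_{x,y\in\Lambda_m}G_\theta(x-y),
\qquad\Lambda_m=[-m,m]^d .
\]
\end{lemma}

\begin{proof}
Let
$\chi_m(p)=\big||\Lambda_m|^{-1}\sum_{x\in\Lambda_m}e^{ip\cdot x}\big|^2$.
By Fourier inversion,
\[
\frac1{|\Lambda_m|^2}\sum_{x,y\in\Lambda_m}\el h_{xy}\er_{n,\theta,0}
=\rho_n(\theta)+\frac1{|\TT_n|}\sum_{p\neq0}\hat G_n(p)\chi_m(p).
\]
The function $\hat L^{-1}$ is integrable for $d\geq3$, and
$\hat L^{-1/2}$ is integrable for $d\geq2$. So for
$\theta\in\Theta_d$ the right side of~\eqref{irb} is integrable. Let
$\eps_m(\theta)$ be its integral against $\chi_m(p)\,dp/(2\pi)^d$.
Letting $n\to\oo$ and using Riemann approximation, we see that every
limit point of $\rho_n(\theta)$ lies in
$[\overline G_m(\theta)-\eps_m(\theta),\overline G_m(\theta)]$.

We have $\chi_m\leq1$, and $\chi_m(p)\to0$ for $p\neq0$. Hence
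$\eps_m\to0$ locally uniformly on $\Theta_d$. It follows that $\rho$
exists and is a locally uniform limit of the continuous functions
$\overline G_m$.
\end{proof}

\subsection{Proof of Theorem~\ref{main_thm}}

By Lemma~\ref{rho_lem} it remains to show that $\rho=M^2$.

Choose $\gamma_j\downarrow0$ and $n_j\to\oo$ such that
$\el Z_0\er_{n_j,\theta,\gamma_j}\to M$. By Lemma~\ref{corr_lem}
and~\eqref{g1_eq}, in these states we have
$\el Z_0Z_x\er\geq\el Z_0\er^2$ and $\el X_0X_x\er\geq0$.
Thus~\eqref{G_eq} gives $G_\theta(x)\geq M^2$ for all $x$, and so
$\rho\geq M^2$.

For the reverse inequality we adapt the moment argument of~\cite{kt}.
Let $m_L$ be the expectation of $Z_0(0)$ when $\gamma=0$ and the
complement of $\Gamma_L$ is pinned. This decreases to a limit $m^+$ as
$L\to\oo$. We first check that $m^+\leq M$.

Pin the seam of the torus. For every $\gamma\geq0$, each spin then has
expectation at least $m^+$. Raising the uniform field from $0$ to
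$\gamma$ therefore raises $\log\Xi^\pin$ by at least
$\gamma m^+|V_n|r$. Without the pinning, it raises $\log\Xi$ by at
most $\gamma\el Z_0\er|V_n|r$, with the expectation taken at field
$\gamma$. By Lemma~\ref{seam_lem} the two increments differ by
$o(|V_n|r)$. Hence $\liminf_n\el Z_0\er_{n,\theta,\gamma}\geq m^+$ for
each $\gamma>0$, and so $M\geq m^+$.

Now take $\gamma=0$, and write
$\overline Z=|\TT_n|^{-1}\sum_{x\in\TT_n}Z_x$. Define $\overline X$
similarly, so that $\rho_n=\el\overline X^2+\overline Z^2\er$. Fix an
integer $\ell\geq1$, and suppose that $x_1,\dots,x_{2\ell}$ are at
mutual $\ell^\oo$-distances at least $4L$. Pinning everything outside
the boxes $x_i+\Gamma_L$ gives
$\el Z_{x_1}\cdots Z_{x_{2\ell}}\er\leq m_L^{2\ell}$. As $n\to\oo$,
the proportion of $2\ell$-tuples which are not so separated tends to
zero. Letting $L\to\oo$ afterwards, we obtain
\[
\limsup_{n\to\oo}\,\el\overline Z^{2\ell}\er\leq M^{2\ell}.
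\]
The state is invariant under rotations in the plane of $X$ and $Z$,
and the commutator of $\overline X$ and $\overline Z$ has norm at most
$2/|\TT_n|$. Therefore
\[
\begin{split}
\el\overline Z^{2\ell}\er
&=\frac1{2\pi}\int_0^{2\pi}
\el(\overline Z\cos\phi+\overline X\sin\phi)^{2\ell}\er\,d\phi\\
&=\binom{2\ell}{\ell}4^{-\ell}\el(\overline X^2+\overline Z^2)^\ell\er+o(1)
\geq\binom{2\ell}{\ell}4^{-\ell}\rho_n^\ell+o(1),
\end{split}
\]
where the last step is Jensen's inequality. Let $n\to\oo$, take
$\ell$th roots, and let $\ell\to\oo$. This gives $\rho\leq M^2$.

Thus $M=\sqrt\rho$ is continuous on $\Theta_d$. It vanishes for
$\lambda<\lambda_\crit$, and hence also at $\lambda_\crit$ when
$0<\lambda_\crit<\oo$.\qed

\begin{remark}\label{crit_rk}
We justify the claim that $0<\lambda_\crit<\oo$ in the two cases named
after Theorem~\ref{main_thm}.

By Lemma~\ref{corr_lem}, the magnetization increases if we delete the
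terms $X_e$ within the layers and let the coefficient of $Z_e$ on each
rung tend to infinity. The two spins of a rung then move as one. The
result is the transverse-field Ising model with coupling $2\lambda$
and transverse field $\delta$. Its magnetization vanishes for small
$\lambda$ if $\beta<\oo$ or $\delta>0$, see~\cite{bjogr}. So
$\lambda_\crit>0$ in both cases.

For $\delta=0$ and $d\geq3$, it is proved in~\cite{dls} that $\rho>0$
when $\beta\lambda$ is large. For $\delta=0$, $\beta=\oo$ and
$d\geq2$, Kennedy, Lieb and Shastry~\cite{kls} proved that $\rho>0$.
By Theorem~\ref{main_thm}, it follows that
$M(\oo,\lambda,\delta)=M(\oo,1,\delta/\lambda)$ is positive for large
$\lambda$. So $\lambda_\crit<\oo$ in both cases.
\end{remark}

\section{Appendix: the Lee--Yang theorem with gates}

We prove Lemma~\ref{ly_lem} by the contraction method
of~\cite{asano,sf}. To a matrix $A$, written in the eigenbasis of $Z$,
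associate the polynomial
\[
f_A(z,z')=\sum_{s,s'}A(s,s')\prod_{x:\,s_x=-1}z_x\prod_{x:\,s'_x=-1}z'_x .
\]

\begin{lemma}\label{gate_lem}
If $g=1+ah_{xy}$ with $0\leq a\leq1$, then $f_g\neq0$ whenever all its
variables lie in the open unit disc.
\end{lemma}

\begin{proof}
On a single site, the matrices $1$, $Z$ and $X$ have the polynomials
$1+zz'$, $1-zz'$ and $z+z'$. The sites other than $x$ and $y$ thus
contribute nonzero factors, which we ignore. Put
\[
\alpha=\frac{1+iz}{1-iz},\qquad\alpha'=\frac{1+iz'}{1-iz'},\qquad
\nu=(1-iz)(1-iz').
\]
Then $\alpha$ and $\alpha'$ have positive real parts, and $\nu\neq0$.
The polynomials of $1$, $Z+iX$ and $Z-iX$ equal
$\nu(\alpha+\alpha')/2$, $\nu\alpha\alpha'$ and $\nu$, respectively.
Hence $f_g=\frac14\nu_x\nu_y\mathcal Q$, where
\[
\mathcal Q=(\alpha_x+\alpha_x')(\alpha_y+\alpha_y')
+2a(\alpha_x\alpha_x'+\alpha_y\alpha_y').
\]
With $\sigma=\alpha+\alpha'$ and $\tau=\alpha-\alpha'$ this reads
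\[
\mathcal Q=\tfrac{1+a}4(\sigma_x+\sigma_y)^2-\tfrac{1-a}4(\sigma_x-\sigma_y)^2
-\tfrac a2(\tau_x^2+\tau_y^2).
\]
So the real quadratic form $\mathcal Q$ has only one positive
eigenvalue. Suppose that $\mathcal Q(u+iv)=0$, where $u,v\in\RR^4$ and
$u$ has positive entries. Then $\mathcal Q(v)=\mathcal Q(u)>0$, and
$u$ and $v$ are orthogonal with respect to $\mathcal Q$. This makes
$\mathcal Q$ positive definite on a plane, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{ly_lem}]
Suppose that $c_0+c_1z+c_2z'+c_3zz'$ has no zero with $|z|,|z'|<1$.
Setting $z=z'$ shows that $c_0\neq0$ and $|c_3|\leq|c_0|$. So
$c_0+c_3u\neq0$ for $|u|<1$. This is Asano's contraction.

Let $g_1,\dots,g_m$ be matrices as in Lemma~\ref{gate_lem}. In the
product $\prod_if_{g_i}(z^{(i)},z'^{(i)})$, contract $z'^{(i)}_x$ with
$z^{(i+1)}_x$, for every site $x$ and every $i$ modulo $m$. It follows
that
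\begin{equation}\label{asano_eq}
\tr\prod_{i=1}^m\Big(g_i\bigotimes_x\mathrm{diag}(1,u_{i,x})\Big)\neq0
\qquad\mbox{if }|u_{i,x}|<1\mbox{ for all }i,x .
\end{equation}

Replace the pinning in $\Xi_\Gamma[Y,\eta]$ by a large finite field,
and apply the Lie--Trotter formula with time step $\eps$. The pair
terms of $K$ are nonnegative multiples of the $h_e$, so they produce
factors $1+\eps J h_e$ with $J\geq0$. The gates have the same form. A
field $\kappa$ produces the factor
$e^{\eps\kappa}\mathrm{diag}(1,e^{-2\eps\kappa})$. Up to a nonzero
factor we thus obtain a trace of the form~\eqref{asano_eq}, in which
all $|u_{i,x}|\leq1$ when $\operatorname{Re}\eta>0$.

Multiply every $u_{i,x}$ by a number $s<1$. The resulting function of
$\eta$ has no zero in the right half-plane. Now let $s\uparrow1$, then
$\eps\downarrow0$, and finally let the pinning field tend to infinity.
After normalization, each of these limits is locally uniform in $\eta$
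and is positive for real $\eta$. By Hurwitz's theorem, none of them
has a zero in the right half-plane.
\end{proof}

\end{document}
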